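# Carleson's theorem for noncommutative Fourier series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet sums of an operator-valued $L_2$ function converge almost uniformly along the full sequence. The same holds in $L_p$ for $2\le p<\infty$, for every trace-preserving circle action on a semifinite von Neumann algebra, and for cubic partial sums on quantum tori. The range $p\ge2$ is optimal. The proof rests on an endpoint estimate $L_2\times L_2\to L_{1,\infty}$ for the operator-valued triangular Hilbert transform.

## 1. Introduction

Let $\mathcal M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. A sequence $x_N$ converges to $x$ *almost uniformly* (a.u.) if for every $\varepsilon>0$ there is a projection $e$ with $\tau(1-e)<\varepsilon$ and $\|(x_N-x)e\|_\infty\to0$. This is Lance's substitute for almost everywhere convergence. We write $\|\sup^+_Nx_N\|_p$ for the norm of the Pisier–Junge space $L_p(\mathcal M;\ell_\infty)$; see [HWW, Chapter 1].

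Let $\alpha$ be a $\sigma$-weakly continuous, trace-preserving action of $\mathbb T=\mathbb R/\mathbb Z$ on $\mathcal M$. For $x\in L_p(\mathcal M)$ put
$$\hat x(k)=\int_{\mathbb T}\alpha_t(x)e^{-2\pi ikt}\,dt,\qquad S_Nx=\sum_{|k|\le N}\hat x(k).$$
For the translation action on $L_\infty(\mathbb T)\bar\otimes\mathcal N$, these are the usual Dirichlet sums of an operator-valued function.

A guiding question of Hong, Wang and Wang [HWW] is when noncommutative Fourier series converge pointwise along the full sequence, rather than along a subsequence. For Dirichlet sums this asks for a noncommutative version of Carleson's theorem [Ca].

### Previous results

- Chen, Xu and Yin [CXY] treated Fejér, Poisson and Bochner–Riesz means on quantum tori. General summation methods on groups and quantum groups are treated in [HWW].
- For Dirichlet sums, [HWW, Proposition 4.12 and Remark 4.13] gives convergence for $x\in L_2$ along a sparse sequence, which is lacunary in the case of tori.
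- The Menshov–Rademacher theorems of Defant and Junge [DJ] handle the full sequence under an extra logarithmic condition on the coefficients.
- Hytönen and Lacey [HL] proved convergence in the norm of $L_p(\mathcal N)$ at almost every point of $\mathbb T$. This is a different notion, and for a general action it yields only norm convergence.

To my knowledge, almost uniform convergence of the full sequence was not known for any $p$.

### New results

**Theorem A.** Let $2\le p<\infty$ and $x\in L_p(\mathcal M)$.

1. For every $\lambda>0$ there is a projection $e\in\mathcal M$ such that
$$\sup_N\|(S_Nx)e\|_\infty\le\lambda,\qquad \tau(1-e)\le\big(Cp\,\|x\|_p/\lambda\big)^p,$$
where $C$ is an absolute constant.
2. $S_Nx\to x$ almost uniformly.
3. If $p>2$, then $\|\sup_N^+S_Nx\|_p\le C_p\|x\|_p$.

Assertion 2 is false for every $1\le p<2$, even when the trace is finite.

**Corollary.** Let $\mathbb T^d$ act on $(\mathcal M,\tau)$ as above. Assertions 1–3 hold for the cubic sums $\sum_{|k|_\infty\le N}\hat x(k)$, with constants depending also on $d$. In particular they hold on every quantum torus.

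Theorem A follows from estimates for the triangular Hilbert transform. Let $\gamma_t$ be the Gaussian density of variance $t$, periodized to $\mathbb T$. Set
$$\psi_t=t^{3/2}\gamma_{3t}''',\qquad K=\int_0^\infty m(t)\,\psi_t\,\frac{dt}t,$$
where $m$ is measurable, $|m|\le1$, and $m$ has compact support in $(0,\infty)$. For $m=1_{[1/R,R]}$, the kernel $K$ is a smooth truncation of a multiple of the Hilbert kernel. For operator-valued functions on $\mathbb T^2$ define
$$B(F,G)(w,u)=\int_{\mathbb T}F(u,v)\,G(v,w)\,K(u+v+w)\,dv .$$
Their norms are taken in $L_\infty(\mathbb T^2)\bar\otimes\mathcal M$, with the trace $\varphi=\int\otimes\,\tau$.

**Theorem B.** The following estimates hold uniformly in $m$ and $\mathcal M$.

1. If $2\le p<\infty$ and $1/r=1/2+1/p$, then $\|B(F,G)\|_{r,\infty}\le Cp\,\|F\|_2\|G\|_p$.
2. If $2<p_1,p_2,p_3<\infty$ and $\sum1/p_j=1$, then $\|B(F,G)\|_{p_3'}\le C_{p_1,p_2}\|F\|_{p_1}\|G\|_{p_2}$.

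For scalar functions, the bound $L_3\times L_3\to L_{3/2}$ is a recent theorem of OpenAI [O1, O2]. As far as I know, the other exponents and the endpoint estimates in Theorem B are new even for scalar functions.

### Method and scope

Section 3 adapts the matrix energy method of [O1, O2] to finite von Neumann algebras. The energy, its heat dissipation and the mixed trace inequality are due to those papers; we prove the versions we need. The relation between the scalar triangular Hilbert transform and Carleson's operator is explained in [KTZ].

There are two main new steps.

- **Stopping the energy** (Section 4). We stop two inputs with Cuculescu projections, one from the left and one from the right. The resulting jumps of the cubic energy are controlled by $L_2$ norms.
- **A determinant argument** (Section 6). A greedy choice of the exceptional projection produces a triangular operator with large diagonal. Theorem B bounds its singular numbers, and the Fuglede–Kadison determinant compares the two.

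We do not prove the strong type $(2,2)$ inequality, and we do not address the weaker bilateral convergence for $1<p<2$.

## 2. Conventions

The notation $\lesssim$ hides an absolute constant, unless a subscript indicates otherwise. For $s\in\mathbb T$, $|s|$ is the distance to $0$.

Let $\mu_t(x)$ denote the generalized singular numbers, so that $\|x\|_{r,\infty}=\sup_t t^{1/r}\mu_t(x)$. We use the following standard facts (see [FK, PX]):
$$\mu_{s+t}(x+y)\le\mu_s(x)+\mu_t(y),\qquad \mu_t(axb)\le\|a\|_\infty\|b\|_\infty\mu_t(x),$$
$$\mu_t(x)\le t^{-1/p}\|x\|_p,\qquad |\tau(xy)|\le\int_0^\infty\mu_t(x)\mu_t(y)\,dt,$$
$$\int_0^s\mu_t(x)\,dt=\sup\{|\tau(xh)|:\|h\|_\infty\le1,\ \|h\|_1\le s\}.\tag{2.1}$$
Also, $\mu_t(x)=0$ when $t$ is at least the trace of the support of $x$.

Indices $j$ are taken modulo 3. Define the cyclically symmetric forms
$$\Lambda_t(F_1,F_2,F_3)=\int_{\mathbb T^3}\tau\big(F_1(u,v)F_2(v,w)F_3(w,u)\big)\,\psi_t(u+v+w)\,du\,dv\,dw$$
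and $\Lambda=\int m(t)\Lambda_t\,dt/t$. Thus $\Lambda(F_1,F_2,F_3)=\varphi(B(F_1,F_2)F_3)$.

**Reduction.** For fixed $m$, Hölder's inequality shows that $B$ is continuous from $L_q\times L_p$ to $L_r$ whenever $1/r=1/q+1/p\le1$. Dyadic step functions with values in corners of finite trace are dense in these spaces. So in Sections 3–5 we may assume that $\tau$ is finite.

We may also assume that all functions are $\mathcal M$-valued and constant on products of *cells*, meaning dyadic intervals of a fixed length $2^{-L}$. We replace $B$ by its conditional expectation onto these step functions, which does not change $\Lambda$. All our bounds are independent of $L$, so Theorem B follows on letting $L\to\infty$.

## 3. The energy estimate

To a step function $F_j$ we associate the matrix $\mathbf F_j=(F_j(I,I'))_{I,I'}$ indexed by cells. It belongs to the finite algebra $\mathfrak M=M_{2^L}(\mathcal M)$, with trace $\operatorname{tr}=\operatorname{Tr}\otimes\tau$.

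Let $g(c,t)$ be the scalar diagonal matrix with entries $\int_I\gamma_t(c-u)\,du$. These entries are positive and sum to 1, and $\partial_tg=\frac12\partial_c^2g$. Fix $\kappa=6/5$. Comparison of Gaussians gives
$$g(c,t)\le\sqrt\kappa\,g(c,\kappa t),\qquad|\partial_cg(c,t)|\lesssim t^{-1/2}g(c,\kappa t).\tag{3.1}$$

Let $a=(a_1,a_2,a_3)$ be one of the three permutations of $(1,\kappa,\kappa)$. For $c\in\mathbb T^3$ put
$$g_j=g(c_j,a_jt),\qquad X_j=g_j^{1/2}\mathbf F_j\,g_{j+1}^{1/2},\qquad R_j=[\,X_j\ \ X_{j-1}^*\,],$$
$$A_j=R_jR_j^*=X_jX_j^*+X_{j-1}^*X_{j-1}.$$
Give $\Pi=\{c\in\mathbb T^3:c_1+c_2+c_3=0\}$ its Haar probability measure. Any two coordinates on $\Pi$ are independent and uniform. For $F=(F_1,F_2,F_3)$ define
$$E_a(t;F)=\sum_j\int_\Pi\operatorname{tr}A_j^{3/2},\qquad\mathcal E(t;F)=\sum_aE_a(t;F).$$

**Proposition 3.1.** For $0<t_0<t_1$,
$$\int_{t_0}^{t_1}|\Lambda_t(F)|\,\frac{dt}t\lesssim\mathcal E(t_0;F)-\mathcal E(t_1;F).$$

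### Two preliminary facts

For positive invertible $A,A'$ in a finite algebra, let
$$Q_{A,A'}(Z)=\big\langle Z,(\mathsf L_{\sqrt A}+\mathsf R_{\sqrt{A'}})^{-1}Z\big\rangle_{L_2},\qquad Q_A=Q_{A,A},$$
where $\mathsf L$ and $\mathsf R$ denote left and right multiplication. The square root is operator monotone and inversion reverses order. Hence, for $b>0$,
$$A\le b\tilde A,\quad A'\le b\tilde A'\quad\Longrightarrow\quad Q_{\tilde A,\tilde A'}\le\sqrt b\;Q_{A,A'}.\tag{3.2}$$

The function $\Phi(A)=\operatorname{tr}A^{3/2}$ is smooth on the positive invertible elements, with derivative $Z\mapsto\frac32\operatorname{tr}(\sqrt A\,Z)$. The derivative $Y$ of the square root in the direction $Z$ solves $\sqrt A\,Y+Y\sqrt A=Z$. So the Hessian of $\Phi$ at $A$ is $\frac32Q_A$.

For $X,D,Y\in\mathfrak M$ define the increasing limit
$$\Gamma(X,D,Y)=\lim_{\varepsilon\downarrow0}Q_{\varepsilon+XX^*,\,\varepsilon+Y^*Y}(XDY).$$

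**Lemma 3.2.** For arbitrary $X_j,D_j\in\mathfrak M$,
$$|\operatorname{tr}(D_1X_1D_2X_2D_3X_3)|\le6\max_j\|D_j\|_\infty\sum_j\Gamma(X_{j-1},D_j,X_j).$$

*Proof.* Write $X_j=V_js_j$ with $V_j$ unitary and $s_j=|X_j|$, and put $C_j=D_jV_j$. The trace equals $\operatorname{tr}(C_1s_1C_2s_2C_3s_3)$. The spectral theorem for the commuting left and right multiplications gives
$$\Gamma_j:=\Gamma(X_{j-1},D_j,X_j)=\iint_{\xi,\eta>0}\frac{\xi^2\eta^2}{\xi+\eta}\,d\nu_j(\xi,\eta),$$
where $\nu_j(E\times E')=\|1_E(s_{j-1})C_j1_{E'}(s_j)\|_2^2$.

Decompose each $s_j$ using the projections $P_{j,k}=1_{(2^{k-1},2^k]}(s_j)$. Divide the triples $(k_1,k_2,k_3)$ into three classes, according to the last position at which the maximum occurs.

Consider position 3, and put $s_{j,k}=s_j1_{(0,2^k]}(s_j)$. The contribution of this class has modulus at most
$$\|D_2\|_\infty\sum_k2^k\,\|P_{3,k}C_1s_{1,k}\|_2\,\|s_{2,k}C_3P_{3,k}\|_2 .$$
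If $2^{k-1}<\xi\le2^k$ and $0<\eta\le2^k$, then $2^k\eta^2\le6\xi^2\eta^2/(\xi+\eta)$. By Cauchy–Schwarz, the sum is at most $6\sqrt{\Gamma_1\Gamma_3}$.

The other two classes are handled cyclically, with some cutoffs $2^k$ replaced by $2^{k-1}$. Adding the three bounds proves the lemma. ∎

### Proof of Proposition 3.1

**Step 1: dissipation.** Fix $a$, write $\partial_j=\partial/\partial c_j$, and put $D_j=g_j^{-1}\partial_jg_j$. We claim that
$$\int_{t_0}^{t_1}\!\int_\Pi\sum_j\Gamma(X_{j-1},D_j,X_j)\,dt\le E_a(t_0;F)-E_a(t_1;F).\tag{3.3}$$

Fix $\varepsilon>0$ and let $e_j=\Phi(\varepsilon+A_j)$. This differs from $\Phi(\varepsilon+R_j^*R_j)$ by a constant. Put
$$\rho_j=Q_{\varepsilon+R_j^*R_j}(R_j^*D_jR_j),$$
$$\sigma_j^+=Q_{\varepsilon+A_{j+1}}(X_j^*D_jX_j),\qquad\sigma_j^-=Q_{\varepsilon+A_{j-1}}(X_{j-1}D_jX_{j-1}^*).$$

With the other weights fixed, $R_j^*R_j$ is linear in $g_j$. With $g_j$ fixed, $A_j$ is the sum of a term linear in $g_{j+1}$ and a term linear in $g_{j-1}$. Apply the chain rule and the heat equation to each of the three weights separately. This gives
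$$2\partial_te_j=\sum_ia_i\partial_i^2e_j-\tfrac32\big(a_j\rho_j+a_{j+1}\sigma_{j+1}^-+a_{j-1}\sigma_{j-1}^+\big).$$
Since $\partial_{j+1}\partial_{j-1}A_j=0$, positivity of the Hessian also gives
$$\partial_{j+1}\partial_{j-1}e_j\le\tfrac34\big(\sigma_{j+1}^-+\sigma_{j-1}^+\big).$$

The fields $\partial_i-\partial_l$ are tangent to $\Pi$. Therefore $\int_\Pi\partial_i\partial_le_j$ is independent of $i$ and $l$. Using $\sum a_i=17/5$ and summing over $j$, we obtain
$$-\frac43\frac d{dt}\sum_j\int_\Pi e_j\ge\sum_j\int_\Pi\Big[a_j\rho_j-\big(\tfrac{17}{10}-a_j\big)(\sigma_j^++\sigma_j^-)\Big].\tag{3.4}$$

Next, we have
$$R_j^*R_j\le2\operatorname{diag}(X_j^*X_j,\;X_{j-1}X_{j-1}^*).$$
The two diagonal blocks on the right are dominated by $A_{j+1}$ and $A_{j-1}$ respectively. The lower left block of $R_j^*D_jR_j$ is $X_{j-1}D_jX_j$. Thus (3.2) yields
$$\sqrt2\,\rho_j\ge\sigma_j^++\sigma_j^-+2\Gamma_j^\varepsilon,$$
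where $\Gamma_j^\varepsilon$ is the expression that increases to $\Gamma(X_{j-1},D_j,X_j)$.

Since $a_j\ge1$ and $7/10<1/\sqrt2$, the bracket in (3.4) is at least $\sqrt2\,\Gamma_j^\varepsilon\ge\frac43\Gamma_j^\varepsilon$. Integrating in $t$ and letting $\varepsilon\downarrow0$ proves (3.3).

**Step 2: the form.** Put
$$h_j=g(c_j,\kappa t),\qquad\tilde X_j=h_j^{1/2}\mathbf F_jh_{j+1}^{1/2},\qquad\tilde D_j=h_j^{-1}\partial_cg(c_j,t).$$
The function $\gamma_t'*\gamma_t'*\gamma_t'=\gamma_{3t}'''$ is odd, so
$$\Lambda_t(F)=-t^{3/2}\int_\Pi\operatorname{tr}(\tilde D_1\tilde X_1\tilde D_2\tilde X_2\tilde D_3\tilde X_3).$$
By (3.1), $\|\tilde D_j\|_\infty\lesssim t^{-1/2}$. Lemma 3.2 gives
$$t^{-1}|\Lambda_t(F)|\lesssim\sum_j\int_\Pi\Gamma(\tilde X_{j-1},\tilde D_j,\tilde X_j).$$

For the $j$th term, choose the permutation $a$ with $a_j=1$. Then $\tilde X_{j-1}\tilde D_j\tilde X_j=X_{j-1}D_jX_j$, and (3.1) gives
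$$X_{j-1}X_{j-1}^*\le\sqrt\kappa\,\tilde X_{j-1}\tilde X_{j-1}^*,\qquad X_j^*X_j\le\sqrt\kappa\,\tilde X_j^*\tilde X_j.$$
By (3.2), $\Gamma(\tilde X_{j-1},\tilde D_j,\tilde X_j)\le\kappa^{1/4}\Gamma(X_{j-1},D_j,X_j)$. Now apply (3.3). ∎

## 4. Stopping the energy

Products of functions in this section are pointwise.

**Proposition 4.1.** Let $W_1(u,v)$ and $W_2(v,w)$ be positive step functions, and put $n=\varphi(W_1)+\varphi(W_2)$. There are projection-valued step functions $\zeta(w,u)$ and $\zeta'(w,u)$, depending only on $W_1$ and $W_2$, such that
$$\varphi(1-\zeta)+\varphi(1-\zeta')\le6n$$
and
$$\int_0^n\mu_t\big(\zeta\,B(F_1,F_2)\,\zeta'\big)\,dt\lesssim n$$
whenever $F_1F_1^*\le W_1$ and $F_2^*F_2\le W_2$.

The projections come from the constructions of Cuculescu [Cu] and Parcet [Pa]. Step 2 below is related to the off-diagonal estimate in [CCP].

*Proof.* **Step 1: the projections.** Let $\mathbb E_k$ denote averaging in $v$ over dyadic intervals of length $2^{-k}$. Set $q_{-1}=1$ and, for $k\ge0$,
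$$\pi_k=1_{(1,\infty)}\big(q_{k-1}(\mathbb E_kW_1)q_{k-1}\big),\qquad q_k=q_{k-1}-\pi_k.$$
The $\pi_k$ are mutually orthogonal and vanish for $k>L$. They satisfy
$$q_k(\mathbb E_kW_1)q_k\le1,\qquad\pi_k\le\pi_k(\mathbb E_kW_1)\pi_k.\tag{4.1}$$
Define $q'_k$ and $\pi'_k$ in the same way from $W_2$, again averaging in $v$. Put
$$n_k=\varphi(\pi_kW_1)+\varphi(\pi_k'W_2).$$
Then $\varphi(\pi_k)+\varphi(\pi_k')\le n_k$ and $\sum_kn_k\le n$.

Let $F_1^k=q_kF_1$ and $F_2^k=F_2q'_k$. On positive functions $\mathbb E_k\le2\mathbb E_{k-1}$. Hence, for $k\ge1$ and $l\in\{k-1,k\}$,
$$\mathbb E_k(F_1^lF_1^{l*})\le2,\qquad\mathbb E_k(F_2^{l*}F_2^l)\le2.\tag{4.2}$$

Write $I_k(u)$ for the dyadic interval of length $2^{-k}$ containing $u$. Let $1-\zeta(w,u)$ be the supremum of the projections $\pi_k(u,J)$, taken over all $k\ge0$ and all dyadic $J$ of length $2^{-k}$ such that
$$\operatorname{dist}\big(0,\;I_k(u)+J+I_k(w)\big)\le2^{-k}.$$
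Define $\zeta'$ likewise from the projections $\pi'_k(J,w)$. Once two of the three intervals are fixed, there are at most six choices for the third. This proves the trace bound.

By (2.1), it suffices to prove $|\Lambda(F_1,F_2,F_3)|\lesssim n$ when
$$F_3=\zeta'F_3\zeta,\qquad\|F_3\|_\infty\le1,\qquad\|F_3\|_2^2\le n.$$
For such $F_3$,
$$F_3(w,u)\pi_k(u,v)=0=\pi'_k(v,w)F_3(w,u)\quad\text{if }|u+v+w|\le2^{-k}.\tag{4.3}$$

Put $F^k=(F_1^k,F_2^k,F_3)$, and define the stopped form
$$\Lambda^{\rm st}=\int_{1/4}^\infty m(t)\Lambda_t(F^0)\frac{dt}t+\sum_{k\ge1}\int_{4^{-k-1}}^{4^{-k}}m(t)\Lambda_t(F^k)\frac{dt}t.$$

**Step 2: the error made by stopping.** For $k=0$, (4.3) holds everywhere, so $\Lambda_t(F)=\Lambda_t(F^0)$. Telescoping gives
$$\Lambda(F)-\Lambda^{\rm st}=\sum_{k\ge1}\int_0^{4^{-k}}m(t)\Big[\Lambda_t(\pi_kF_1,F_2^{k-1},F_3)+\Lambda_t(F_1^k,F_2\pi'_k,F_3)\Big]\frac{dt}t.$$

By (4.3), only the region $|u+v+w|>2^{-k}$ contributes to the $k$th term. Since $|\psi_t(s)|\lesssim\sqrt t\,|s|^{-2}$, for $|s|>2^{-k}$ we have
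$$\int_0^{4^{-k}}|\psi_t(s)|\frac{dt}t\lesssim\omega_k(s):=2^k(1+2^k|s|)^{-2}.$$
The function $\omega_k$ has integral at most 2. It varies by a factor of at most 4 on intervals of length $2^{-k}$.

At each point $(u,v,w)$, Cauchy–Schwarz gives
$$|\tau(\pi_kF_1F_2^{k-1}F_3)|\le\tau(\pi_kW_1)+\tau\big(\pi_kF_3^*|F_2^{k-1}|^2F_3\pi_k\big).$$
In the last term, $F_3\pi_k$ is constant in $v$ on each dyadic interval of length $2^{-k}$. By (4.2), the average of that term over such an interval is at most $2\tau(\pi_k)$. Integration against $\omega_k(u+v+w)$ therefore gives a bound $\lesssim n_k$.

The second form is estimated in the same way, starting from
$$|\tau(F_1^kF_2\pi'_kF_3)|\le\tau(\pi'_kW_2)+\tau\big(\pi'_kF_3F_1^kF_1^{k*}F_3^*\pi'_k\big).$$
Summing over $k$, we get $|\Lambda(F)-\Lambda^{\rm st}|\lesssim n$.

**Step 3: the size of the energy.** Choose $l$ so large that $m$ vanishes on $(0,4^{-l-1})$. Proposition 3.1 gives
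$$|\Lambda^{\rm st}|\lesssim\mathcal E(4^{-l-1};F^l)+\sum_{k=1}^l\big[\mathcal E(4^{-k};F^{k-1})-\mathcal E(4^{-k};F^k)\big].\tag{4.4}$$

Fix $k\ge1$, $t=4^{-k}$, a permutation $a$ and a point $c\in\Pi$. Form $X_j,R_j,A_j$ from $F^{k-1}$. For a dyadic interval $J$ of length $2^{-k}$, let
$$\theta_J=|J|\sup_{v\in J}\gamma_{a_2t}(c_2-v)\lesssim\big(1+2^k\operatorname{dist}(c_2,J)\big)^{-4}.$$
Then
$$\sum_J\theta_J\lesssim1,\qquad\int_{\mathbb T}\theta_J^{1/2}\,dc_2\lesssim|J|.\tag{4.5}$$

Write $g_j(I)$ for the diagonal entries of $g_j$. For $u$ in a cell $I$,
$$(A_1)_{II}=g_1(I)\Big[\int\gamma_{a_2t}(c_2-v)\,(F_1^{k-1}F_1^{k-1\,*})(u,v)\,dv+\int\gamma_{a_3t}(c_3-w)\,|F_3(w,u)|^2\,dw\Big].$$
There is an analogous formula for $A_3$. From (4.2), (4.5) and $\|F_3\|_\infty\le1$ we get
$$\|(A_1)_{II}\|_\infty\lesssim g_1(I),\qquad\|(A_3)_{II}\|_\infty\lesssim g_3(I).\tag{4.6}$$

Estimating row by row gives $\|R_j\|_\infty^2\le\sum_I\|(A_j)_{II}\|_\infty$. So $R_1$ and $R_3$ have norm $\lesssim1$. Between them they contain all three $X_j$, up to adjoints. Hence
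$$\|X_j\|_\infty+\|A_j\|_\infty\lesssim1\qquad(j=1,2,3).\tag{4.7}$$
In particular, $\operatorname{tr}A_j^{3/2}\lesssim\|X_j\|_2^2+\|X_{j-1}\|_2^2$. Taking $k=l+1$ and integrating over $\Pi$, we find
$$\mathcal E(4^{-l-1};F^l)\lesssim\sum_j\|F_j\|_2^2\lesssim n.$$

**Step 4: the jumps.** Keep the notation of Step 3. Passing from $F^{k-1}$ to $F^k$ subtracts matrices $\Delta_1,\Delta_2$ from $X_1,X_2$. These are the weighted matrices of $\pi_kF_1$ and $F_2\pi'_k$.

Hölder's and Young's inequalities give the convexity inequality
$$\|R\|_3^3-\|R-\Delta\|_3^3\le3\operatorname{Re}\operatorname{tr}\big(\Delta^*(RR^*)^{1/2}R\big).$$
Applying it to each $R_j$ shows that $\sum_j\operatorname{tr}A_j^{3/2}$ decreases by at most
$$3|\operatorname{tr}(\Delta_1^*Y_1)|+3|\operatorname{tr}(\Delta_2^*Y_2)|,\qquad Y_j=A_j^{1/2}X_j+X_jA_{j+1}^{1/2}.$$
By (4.7), we have the operator inequalities $Y_1Y_1^*\lesssim A_1$ and $Y_2^*Y_2\lesssim A_3$.

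Fix a cell $I$ and a dyadic interval $J$ of length $2^{-k}$. We may assume $k\le L$, since otherwise there is no jump. Write
$$\pi=\pi_k(I,J),\qquad b(I,J)=\tau\big(\pi\,(\mathbb E_kW_1)(I,J)\big).$$
By (4.1), $\tau(\pi)\le b(I,J)$. For cells $I'\subset J$ we have $(\Delta_1)_{II'}=\pi(\Delta_1)_{II'}$, and
$$\sum_{I'\subset J}\|(\Delta_1)_{II'}\|_2^2\le g_1(I)\,\theta_J\,b(I,J).$$
By (4.6),
$$\sum_{I'\subset J}\|\pi(Y_1)_{II'}\|_2^2\le\tau\big(\pi(Y_1Y_1^*)_{II}\big)\lesssim g_1(I)\,b(I,J).$$
Cauchy–Schwarz now gives
$$|\operatorname{tr}(\Delta_1^*Y_1)|\lesssim\sum_{I,J}g_1(I)\,\theta_J^{1/2}\,b(I,J).$$

Integrate in $(c_1,c_2)$. By (4.5), the result is $\lesssim\sum_{I,J}|I||J|\,b(I,J)=\varphi(\pi_kW_1)$.

The same argument applies to $\Delta_2^*$ and $Y_2^*$, with $A_3$, $g_3$ and $\pi'_k$ in place of $A_1$, $g_1$ and $\pi_k$. It gives the bound $\varphi(\pi'_kW_2)$. Thus the $k$th bracket in (4.4) is $\lesssim n_k$, and $|\Lambda^{\rm st}|\lesssim n$. ∎

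## 5. Proof of Theorem B

**Assertion 1 for $p=2$.** Given $n>0$, rescale so that $\|F\|_2^2=\|G\|_2^2=n/2$. Apply Proposition 4.1 with $W_1=FF^*$ and $W_2=G^*G$. Writing $B=B(F,G)$, we have
$$B=\zeta B\zeta'+(1-\zeta)B+\zeta B(1-\zeta').$$
Therefore $\mu_{7n}(B)\le\mu_n(\zeta B\zeta')\lesssim1$. Undoing the scaling gives
$$\mu_t(B(F,G))\lesssim t^{-1}\|F\|_2\|G\|_2\qquad(t>0).\tag{5.1}$$

**Assertion 1 for $2<p<\infty$.** Let $P=1_{(\lambda,\infty)}(|B(F,G)|)$, and suppose that $s=\varphi(P)>0$. Rescale $F$, $G$ and $\lambda$, keeping $P$ fixed, so that $\|F\|_2^2=\|G\|_p^p=s$. We must show that $\lambda\lesssim p$.

After a cyclic relabeling of the variables, apply Proposition 4.1 with $W_1=P$ and $W_2=F^*F$. This gives projections $\zeta,\zeta'$. Put
$$G_0=G\,1_{[0,1]}(|G|),\qquad G'=\zeta'G_0\zeta.$$
We have $\|G-G_0\|_2^2\le s$ and $\|G_0\|_\infty\le1$. The trace bound on $1-\zeta$ and $1-\zeta'$ then gives $\|G-G'\|_2^2\lesssim s$.

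Let $U$ be any step function with $\|U\|_\infty\le1$, and set $H=PU$. Then $HH^*\le P$. By Proposition 4.1 and (5.1), the operator $Z=\zeta B(H,F)\zeta'$ satisfies
$$\int_0^s\mu_t(Z)\,dt\lesssim s,\qquad\mu_t(Z)\lesssim s/t.$$
Cyclic symmetry of $\Lambda$ gives $\varphi(B(F,G')PU)=\varphi(ZG_0)$. Since $\mu_t(G_0)\le\min(1,(s/t)^{1/p})$,
$$|\varphi(B(F,G')PU)|\lesssim s+\int_s^\infty(s/t)^{1+1/p}\,dt\lesssim ps.$$

The function $G'$ does not depend on $U$, so $\|B(F,G')P\|_1\lesssim ps$. Using (5.1) once more, we conclude that
$$\lambda\le\mu_{s/2}\big(B(F,G)P\big)\le\mu_{s/4}\big(B(F,G')P\big)+\mu_{s/4}\big(B(F,G-G')\big)\lesssim p.$$

**Assertion 2.** Suppose that $\|F_j\|_\infty\le1$ and that the support of $F_j$ has trace at most $n_j$. For $2<p<\infty$, assertion 1 gives
$$|\Lambda(F_1,F_2,F_3)|\le\int_0^{n_3}\mu_t(B(F_1,F_2))\,dt\lesssim_pn_1^{1/2}n_2^{1/p}n_3^{1/2-1/p}.$$
These exponents and their cyclic permutations fill the three open sides of the triangle
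$$\Theta=\Big\{\vartheta:\ 0<\vartheta_j<\tfrac12,\ \textstyle\sum_j\vartheta_j=1\Big\}.$$
Taking geometric means, we obtain
$$|\Lambda(F_1,F_2,F_3)|\lesssim_\vartheta\prod_jn_j^{\vartheta_j}\qquad(\vartheta\in\Theta).\tag{5.2}$$

For general $F_j$, put $\lambda_{j,k}=\mu_{2^k}(F_j)$ and decompose
$$F_j=\sum_{k\in\mathbb Z}F_j\,1_{(\lambda_{j,k+1},\lambda_{j,k}]}(|F_j|).$$
The $k$th piece has norm at most $\lambda_{j,k}$ and support of trace at most $2^{k+1}$. The sequence $d_j(k)=2^{k/p_j}\lambda_{j,k}$ has $\ell_{p_j}$ norm $\lesssim\|F_j\|_{p_j}$.

Fix a small $\varepsilon>0$. For each triple $(k_1,k_2,k_3)$, start from $\vartheta_j=1/p_j$. Add $\varepsilon$ at a position where $k_j$ is smallest, and subtract $\varepsilon$ at a position where it is largest. Then (5.2) yields
$$|\Lambda(F_1,F_2,F_3)|\lesssim_{p_1,p_2}\sum_{k_1,k_2,k_3}2^{-\varepsilon(\max k_j-\min k_j)}\prod_jd_j(k_j)\lesssim_\varepsilon\prod_j\|F_j\|_{p_j}.$$
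The last step is Hölder's inequality with $k_2-k_1$ and $k_3-k_1$ fixed. Duality finishes the proof. ∎

## 6. Proof of Theorem A

The trace is again semifinite. Call $x$ a *trigonometric polynomial* if it is the sum of finitely many of its coefficients $\hat x(k)$. By Fejér's theorem, the trigonometric polynomials in $L_p\cap\mathcal M$ are dense in $L_p$.

### Transference

**Lemma 6.1.** Let $P_0,\dots,P_{N_0}$ be mutually orthogonal projections in $\mathcal M$. Let $x$ be a trigonometric polynomial, and put
$$Z=\sum_{N\le N_0}P_N\,y\,S_Nx.$$
With the exponents of Theorem B,
$$\|Z\|_{r,\infty}\lesssim p\,\|y\|_2\|x\|_p,\qquad\|Z\|_{p_3'}\lesssim_{p_1,p_2}\|y\|_{p_1}\|x\|_{p_2}.$$

*Proof.* We may assume that $y=\sum_NP_Ny$. Given integers $j_N$, put
$$\beta_s=\alpha_{2s},\qquad V_s=\exp\Big(2\pi is\sum_Nj_NP_N\Big).$$
Define
$$F(u,v)=\beta_{-u}(V_{u+v}\,y),\qquad G(v,w)=\beta_{v+w}(x).$$
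These functions have the same distributions as $y$ and $x$. The substitution $s=u+v+w$ gives
$$B(F,G)(w,u)=\beta_{-u}(V_{-w}Z_K),\qquad Z_K=\int_{\mathbb T}K(s)\,V_s\,y\,\beta_s(x)\,ds.$$
So $B(F,G)$ has the same distribution as $Z_K$, and Theorem B bounds $Z_K$.

Take $m=1_{[1/R,R]}$. For each integer $\ell$, as $R\to\infty$,
$$\int_{\mathbb T}K(s)e^{2\pi i\ell s}\,ds=(-2\pi i\ell)^3\int_{1/R}^Rt^{1/2}e^{-6\pi^2\ell^2t}\,dt\longrightarrow c_0\operatorname{sgn}\ell,$$
where $c_0\neq0$ is an absolute constant. Hence the bounds hold for the finite sum
$$\sum_{N,k}\operatorname{sgn}(2k+j_N)\,P_N\,y\,\hat x(k).$$
Apply this with $j_N=2N+1$ and with $j_N=-2N-1$. Half the difference of the two sums is $Z$. ∎

### Assertion 1

First let $x\in L_p\cap\mathcal M$ be a trigonometric polynomial, and consider only $N\le N_0$. Start with $e_{-1}=1$. Recursively, take the polar decomposition $(S_Nx)e_{N-1}=U_Nh_N$ and put
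$$P_N=1_{(\lambda,\infty)}(h_N),\qquad e_N=e_{N-1}-P_N.$$
The projections $e_N$ decrease, and $\|(S_Nx)e_N\|_\infty\le\lambda$. Thus $e=e_{N_0}$ satisfies the required norm bound for all $N\le N_0$.

It remains to estimate $s=\tau(P)$, where $P=1-e=\sum_NP_N$. This trace is finite because each $h_N$ lies in $L_p$. We may assume that $s>0$.

Take $y=\sum_NP_NU_N^*$ in Lemma 6.1. Then $\|y\|_2^2=s$ and $Z=\sum_NP_NU_N^*S_Nx$. With $1/r=1/2+1/p$, the lemma gives
$$\mu_t(Z)\le Cp\,s^{1/2}\|x\|_p\,t^{-1/r}.\tag{6.1}$$

On the other hand, $P_NZe_{N-1}=P_Nh_N$. It follows that
$$P_NZP_{N'}=0\quad(N'>N),\qquad P_NZP_N=P_Nh_N\ge\lambda P_N.$$
So $PZP$ is block triangular. In the finite algebra $P\mathcal MP$ it factors as $hT$, where $h=\sum_NP_Nh_N\ge\lambda P$ and $T$ is triangular with identity diagonal.

The Fuglede–Kadison determinant of an invertible $Y\in P\mathcal MP$ is
$$\det Y=\exp\Big(\frac1s\tau(\log|Y|)\Big)=\exp\Big(\frac1s\int_0^s\log\mu_t(Y)\,dt\Big).$$
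It is multiplicative and norm continuous on the invertible elements [FuK]. Conjugating $T$ by $\sum_N\delta^NP_N$ and letting $\delta\to0$ shows that $\det T=1$. Therefore (6.1) gives
$$\lambda\le\det h=\det(PZP)\lesssim p\,s^{1/2-1/r}\|x\|_p=p\,s^{-1/p}\|x\|_p.$$
This is the desired bound on $s$.

For general $x\in L_p$, choose bounded trigonometric polynomials $x_i\to x$ in $L_p$. Let $e^{(i)}$ be the projection just constructed for $x_i$ and $N_0=i$. Let $b$ be a weak-$*$ cluster point of $(e^{(i)})$. Then $0\le b\le1$, and lower semicontinuity of the trace gives
$$\tau(1-b)\le(Cp\|x\|_p/\lambda)^p.$$
For each fixed $N$, the operators $(S_Nx_i)e^{(i)}$ converge along a subnet to $(S_Nx)b$, weakly in $L_p$. Hence $\|(S_Nx)b\|_\infty\le\lambda$.

The projection $e=1_{[1/2,1]}(b)$ now satisfies $\tau(1-e)\le2\tau(1-b)$ and $\sup_N\|(S_Nx)e\|_\infty\le2\lambda$. Replacing $\lambda$ by $\lambda/2$ proves assertion 1.

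### Assertion 2

Given $\delta>0$, choose trigonometric polynomials $x_i$ with $\|x-x_i\|_p\le\delta4^{-i}$. Assertion 1 and Chebyshev's inequality give projections $f_i$ such that $\tau(1-f_i)\lesssim_p\delta^p2^{-ip}$ and
$$\|(x-x_i)f_i\|_\infty\le2^{-i},\qquad\sup_N\|(S_N(x-x_i))f_i\|_\infty\le2^{-i}.$$
Put $e=\bigwedge_{i\ge1}f_i$, so that $\tau(1-e)\lesssim_p\delta^p$. Since $S_Nx_i=x_i$ for large $N$,
$$\limsup_N\|(S_Nx-x)e\|_\infty\le2^{1-i}$$
for every $i$. This proves almost uniform convergence.

### Assertion 3

We use the duality between $L_p(\mathcal M;\ell_\infty)$ and $L_{p'}(\mathcal M;\ell_1)$, together with the decomposition of elements of the latter into positive sequences (see [JX] or [HWW, Proposition 1.2 and Remark 1.3]). They give
$$\|{\sup_N}^+S_Nx\|_p\lesssim\sup\Big|\sum_N\tau(z_NS_Nx)\Big|.$$
The supremum is over finite sequences $z_N\ge0$ with $\|\sum_Nz_N\|_{p'}\le1$.

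Fix such a sequence, indexed by $0\le N\le N_0$. By density we may assume that $x$ is a trigonometric polynomial. Work in $\mathcal M\otimes M_{N_0+1}$ with the action $\alpha\otimes\mathrm{id}$. Apply Lemma 6.1 to
$$x\otimes e_{00},\qquad y=\sum_Nz_N^{1/2}\otimes e_{N0},\qquad P_N=1\otimes e_{NN}.$$
Use the exponents $(p_1,p_2,p_3)=(2p',p,2p')$, which are admissible because $2<p<\infty$. Since $\|y\|_{2p'}\le1$,
$$\Big|\sum_N\tau(z_NS_Nx)\Big|=|(\tau\otimes\operatorname{Tr})(y^*Z)|\lesssim_p\|x\|_p.$$

### Failure for $p<2$

Let $\mathcal R$ be the hyperfinite $\mathrm{II}_1$ factor, and let $\mathcal M=L_\infty(\mathbb T)\bar\otimes\mathcal R$ with its tracial state $\tau$. Choose matrix units $e^{(j)}_{kl}$ of a unital copy of $M_{2^j}$ in $\mathcal R$. Put
$$f=\sum_{j\ge1}f_j,\qquad f_j(t)=\sum_{k=1}^{2^j}e^{(j)}_{1k}\,e^{2\pi i(2^j+k)t}.$$
The frequency blocks are disjoint. Since $f_jf_j^*=2^je^{(j)}_{11}$, we have $\|f_j\|_p=2^{j/2-j/p}$. So $f\in L_p$ for every $1\le p<2$.

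For any projection $e\in\mathcal M$ and any $j$,
$$\tau(e)=\sum_k\|e^{(j)}_{1k}e\|_2^2\le2^{-j}\sum_k\|e^{(j)}_{1k}e\|_\infty^2.$$
Consequently
$$\limsup_N\|(S_Nf-S_{N-1}f)e\|_\infty\ge\tau(e)^{1/2}.$$
Thus $(S_Nf)e$ fails to converge in norm for every nonzero projection $e$. This completes the proof of Theorem A. ∎

### Proof of the Corollary

We use Fefferman's cone decomposition [Fe]. Partition $\mathbb Z^d$ into $2d$ sets, according to the first coordinate $j$ at which $|k_j|$ is maximal and according to whether $k_j\ge0$ or $k_j<0$. Each set is a finite intersection of open or closed half-spaces with integer normal vectors.

The Fourier projection onto such a half-space is a Riesz projection for a circle action. It is bounded on $L_p(\mathcal M)$ for $1<p<\infty$, because this space is UMD [PX]. So $x$ splits into $2d$ pieces, each of norm $\lesssim_{p,d}\|x\|_p$.

On a piece belonging to the coordinate $j$, the cubic sum equals $S_N$ for the $j$th coordinate action. Apply Theorem A to each piece. For assertions 1 and 2 take the infimum of the resulting projections, and for assertion 3 use the triangle inequality. ∎

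## References

[Ca] L. Carleson, *On convergence and growth of partial sums of Fourier series*, Acta Math. 116 (1966), 135–157.

[CCP] L. Cadilhac, J. M. Conde-Alonso and J. Parcet, *Spectral multipliers in group algebras and noncommutative Calderón–Zygmund theory*, J. Math. Pures Appl. 163 (2022), 450–472.

[Cu] I. Cuculescu, *Martingales on von Neumann algebras*, J. Multivariate Anal. 1 (1971), 17–27.

[CXY] Z. Chen, Q. Xu and Z. Yin, *Harmonic analysis on quantum tori*, Comm. Math. Phys. 322 (2013), 755–805.

[DJ] A. Defant and M. Junge, *Maximal theorems of Menchoff–Rademacher type in non-commutative $L_q$-spaces*, J. Funct. Anal. 206 (2004), 322–355.

[Fe] C. Fefferman, *On the convergence of multiple Fourier series*, Bull. Amer. Math. Soc. 77 (1971), 744–745.

[FK] T. Fack and H. Kosaki, *Generalized $s$-numbers of $\tau$-measurable operators*, Pacific J. Math. 123 (1986), 269–300.

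[FuK] B. Fuglede and R. V. Kadison, *Determinant theory in finite factors*, Ann. of Math. 55 (1952), 520–530.

[HL] T. Hytönen and M. Lacey, *Pointwise convergence of vector-valued Fourier series*, Math. Ann. 357 (2013), 1329–1361.

[HWW] G. Hong, S. Wang and X. Wang, *Pointwise convergence of noncommutative Fourier series*, arXiv:1908.00240.

[JX] M. Junge and Q. Xu, *Noncommutative maximal ergodic theorems*, J. Amer. Math. Soc. 20 (2007), 385–439.

[KTZ] V. Kovač, C. Thiele and P. Zorin-Kranich, *Dyadic triangular Hilbert transform of two general functions and one not too general function*, Forum Math. Sigma 3 (2015), e25.

[O1] OpenAI, *The maximal triangular Hilbert transform at the symmetric point*, preprint, 24 September 2026, github.com/openai/math.

[O2] OpenAI, *Annular variation of the triangular Hilbert transform at the symmetric point*, preprint, 5 October 2026, github.com/openai/math.

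[Pa] J. Parcet, *Pseudo-localization of singular integrals and noncommutative Calderón–Zygmund theory*, J. Funct. Anal. 256 (2009), 509–593.

[PX] G. Pisier and Q. Xu, *Non-commutative $L^p$-spaces*, in Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003, 1459–1517.
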